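# Convex Sample Splitting in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how many labelled observations are needed to recover an unknown convex subset of $\mathbb R^d$ up to misclassification probability $\varepsilon$. Under the Gaussian design, the benchmark upper bound is $d^{O(\sqrt d/\varepsilon^2)}$, due to Klivans, O'Donnell, and Servedio (2008). We show that, for $d^{-1/2}\le\varepsilon\le\varepsilon_0$, the logarithm of the sample complexity is $\sqrt d/\varepsilon$ up to logarithmic factors. The estimator is the sign of a kernel average, and its running time is polynomial in the sample size. The gain arises because smoothing blurs a convex boundary at first order in the bandwidth but displaces it only at second order. We obtain the same exponent for the uniform design on the cube, where the earlier bounds known to us are exponential in $d$. The exponent also governs metric entropy, agnostic learning, and sample-based testing of convexity.

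## 1 Introduction

Recovering a convex set from labelled observations is a classical problem in statistics and learning theory. Optimal rates in a fixed dimension go back to work such as Mammen and Tsybakov (1995). In high dimensions, Klivans, O'Donnell, and Servedio (2008, henceforth KOS) show that $d^{O(\sqrt d/\varepsilon^2)}$ Gaussian observations suffice for error $\varepsilon$. They also prove a lower bound, which is $2^{\Omega(\sqrt d)}$ at constant accuracy. De and Servedio (2019) discuss these bounds, and Pesenti, Slot, and Wiedmer (2026) obtain nearly the same upper bound in the agnostic model.

These results leave the dependence on $\varepsilon$ open. It matters because it sits in the exponent: the KOS bound is no better than exponential in $d$ once $\varepsilon\le d^{-1/4}$. For monotone Boolean functions, the usual discrete analogue of convex sets, the exponent is $\sqrt d/\varepsilon$ up to a logarithm (Bshouty and Tamon, 1996; Black, 2024). We prove that convex sets have this exponent too.

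Our model is
$$
y_i=\delta f_K(x_i)+u_i,\qquad f_K(x)=2\cdot\mathbf 1[x\in K]-1, \tag{1}
$$
for $i=1,\dots,n$. The unknown convex set $K\subset\mathbb R^d$ splits the sample, $\delta>0$ is the size of the effect, and $u_i$ is an error. Noiseless learning is the case $\delta=1$, $u_i=0$. The table compares upper bounds on $\log n$ in that case, with constants omitted. In every row we also prove the lower bound $c\sqrt d/\varepsilon$.

| Problem | Earlier bound | This paper |
|---|---|---|
| Estimation, Gaussian design | $\sqrt d\,\varepsilon^{-2}\log d$ (KOS) | $\sqrt d\,\varepsilon^{-1}\log(1/\varepsilon)\log d$ |
| Testing convexity, Gaussian design | $\sqrt d\,\varepsilon^{-2}\log d$ (Chen, Freilich, Servedio, and Sun, 2017) | $\sqrt d\,\varepsilon^{-1}\log(1/\varepsilon)\log d$ |
| Estimation and testing, uniform design on the cube | $d\log(d/\varepsilon)$ (Harms and Yoshida, 2022) | $\sqrt d\,\varepsilon^{-1}\log(1/\varepsilon)\log^2 d$ |

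The starting point is an idea of Lee and Wang (2021). They locate a nonparametric threshold in the plane by a kernel-weighted local fit. They observe that the slope of the threshold affects the local criterion symmetrically, so that it spreads the estimator without biasing it. They also treat a closed contour as a threshold in the radius at each angle. We use both observations, although their asymptotic theory is for a fixed dimension and does not enter our proofs.

The intuition is as follows. Average the labels over Gaussian noise of bandwidth $\sigma$. The average is far from $\pm1$ on a layer around the boundary whose mass can be $\sigma d^{1/4}$. The analysis of KOS pays for this whole layer, and the factor $d^{1/4}$ is sharp (Ball, 1993; Nazarov, 2003). However, the average still has the correct *sign* on most of the layer. For the bandwidths we use, it has the wrong sign on a set of mass only about $\sigma^2\sqrt d$. Hence $\sigma^2$ can be $\varepsilon/\sqrt d$ instead of $\varepsilon^2/\sqrt d$, and the polynomial degree needed to compute the average is about $1/\sigma^2$.

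Three technical points deserve mention. First, thresholding the heat flow at one half is known to approximate motion by mean curvature as $\sigma\to0$ (Merriman, Bence, and Osher, 1992; Evans, 1993). We need a bound at a positive bandwidth, explicit in $d$ and uniform over nonsmooth sets. We derive it from the radial threshold representation and an inequality of Kwapień (1994). Second, a local window in high dimensions contains no data. We therefore compute the kernel average through an orthogonal expansion, which gives a damped form of the low-degree algorithm of Linial, Mansour, and Nisan (1993) and KOS. Third, our bound holds simultaneously for all narrower Gaussian kernels. This permits bandwidths that vary with location, which is how we reach the cube.

Section 2 gives the identification result and the estimator. Section 3 states the upper and lower bounds. Section 4 treats the uniform design, Section 5 gives two applications, and Section 6 lists what remains open. All proofs are in the Appendix.

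Throughout, $\gamma$ is the standard Gaussian measure on $\mathbb R^d$, $Z\sim\gamma$, and $\Phi$ is the standard normal distribution function. We write $|x|$ for the Euclidean norm, $\|A\|$ for the operator norm, and $\triangle$ for symmetric difference. The letters $c$ and $C$ denote positive absolute constants that may change between lines.

## 2 Model Setup

Let $\mu$ be the law of $x_i$. It is either $\gamma$ or the uniform distribution on $[-1,1]^d$. The loss of an estimate $\widehat K$ is $\mu(\widehat K\triangle K)$.

**Assumption A**

*(i) $K$ is closed and convex.*

*(ii) The pairs $(x_i,y_i)$ are i.i.d., with $\mathbb E[u_i|x_i]=0$ and $\mathbb E[y_i^2|x_i]\le1$.*

*(iii) $d^{-1/2}\le\varepsilon\le1/4$.*

Condition (i) imposes no smoothness, boundedness, or minimum mass. Closedness is harmless because the boundary of a convex set is null. Condition (ii) covers labels flipped independently at a constant rate below one half and, after rescaling, additive errors of bounded conditional variance. Condition (iii) is the range of interest, since Theorem 3 shows that exponentially many observations are needed at its lower end.

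We set
$$
\ell=\log(1/\varepsilon),\qquad \sigma=\min\{\varepsilon^{1/2}d^{-1/4},\ \varepsilon/\ell\}. \tag{2}
$$
The first term is the minimum unless $\varepsilon$ is within a factor $\ell^2$ of $d^{-1/2}$. Our first theorem shows that kernel averages at this bandwidth identify $K$, with a margin.

**Theorem 1.** *Under Assumptions A-(i) and A-(iii), there is a Borel set $E$ with $\gamma(E)\le C\varepsilon$ such that*
$$
f_K(x)\,\mathbb E[f_K(x+AZ)]\ \ge\ \sqrt\varepsilon/2
$$
*for every $x\notin E$ and every $d\times d$ matrix $A$ with $\|A\|\le\sigma$.*

We now define the estimator for $\mu=\gamma$. Let $H_a$, $a\in\{0,1,\dots\}^d$, be the orthonormal Hermite polynomials, where $H_a$ has degree $|a|_1=\sum_ja_j$. Put
$$
\rho=(1+\sigma^2)^{-1/2},\qquad k=\lceil4\ell/\sigma^2\rceil,\qquad D=\binom{d+k}{k}.
$$
The first step computes the kernel average
$$
\widehat m(x)=\frac1n\sum_{i=1}^ny_i\sum_{|a|_1\le k}\rho^{|a|_1}H_a(x_i)H_a(x). \tag{3}
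$$
The second step sets $\widehat K=\{x:\widehat m(x)>0\}$. Without the cutoff at degree $k$, the inner sum is the positive Mehler kernel, and the sign of (3) is the local least squares choice between the two regimes. The estimator does not use $\delta$.

## 3 Sample Complexity Results

We begin with the upper bound.

**Theorem 2.** *Let $\mu=\gamma$ and let Assumption A hold. If $n\ge D/(\delta\varepsilon)^2$, then $\mathbb E[\gamma(\widehat K\triangle K)]\le C\varepsilon$. Moreover,*
$$
\log D\le C\,\frac{\sqrt d}{\varepsilon}\,\log(1/\varepsilon)\log d .
$$

The estimator consists of $D$ sample means, so it takes a number of arithmetic operations polynomial in $n$. The noise enters only through the factor $\delta^{-2}$.

To obtain error at most $\varepsilon$ with probability $2/3$, apply the theorem at accuracy $\varepsilon/(3C)$ and use Markov's inequality. If that accuracy is below $d^{-1/2}$, append $O(d)$ independent dummy coordinates to the data, and freeze them at a fresh random value in the output. This changes only the constants. The same remark applies to Theorem 4 below.

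The next theorem shows that the exponent $\sqrt d/\varepsilon$ cannot be reduced. An *$\varepsilon$-test of convexity* observes i.i.d. pairs $(x_i,\mathbf 1[x_i\in G])$ for an unknown Borel set $G$. It must accept with probability at least $2/3$ if $G$ is convex. It must reject with probability at least $2/3$ if $\mu(G\triangle K)>\varepsilon$ for all convex $K$. An *$\varepsilon$-net* is a family of convex sets that comes within $\mu$-distance $\varepsilon$ of every convex set. Let $\mathcal H(\varepsilon)$ be the logarithm of the smallest size of such a net.

**Theorem 3.** *There are absolute constants $c,\varepsilon_0>0$ such that, for either design and $d^{-1/2}\le\varepsilon\le\varepsilon_0$, each of the following is at least $\exp(c\sqrt d/\varepsilon)$:*

*(i) the sample size of any $\varepsilon$-test of convexity;*

*(ii) the metric entropy $\mathcal H(\varepsilon)$;*

*(iii) the number of noiseless labels needed to estimate every convex set within $\varepsilon$ with probability $2/3$, even if the points to be labelled are chosen adaptively.*

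The proof uses the random polytopes of Nazarov (2003). KOS use them for learning, and Chen et al. (2017) compare them with independent labels for testing. We tune their construction to the whole range of $\varepsilon$ and to both designs. The upper bounds are our main contribution.

Theorems 2 and 3 locate the accuracy at which the problem becomes exponentially hard. A sample of size $e^{o(d)}$ suffices whenever $\varepsilon\sqrt d/\log^2d\to\infty$, and $e^{\Omega(d)}$ observations are needed when $\varepsilon=O(d^{-1/2})$. The KOS bound is subexponential only above $d^{-1/4}$.

## 4 Uniform Design

Now let $\mu=\nu^{\otimes d}$, where $\nu$ is uniform on $[-1,1]$. A kernel of constant bandwidth would push almost every point out of the cube. We therefore shrink the bandwidth in each coordinate near the faces.

Put $\Lambda=\sqrt{12\log d}$ and $b=\sigma/(8\Lambda)$. Let $X\sim\nu$, and let $V$ be an independent standard normal variable conditioned on $|V|\le1/(4b)$. Define
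$$
Y=X+b(1-X^2)V .
$$
Then $Y\in[-1,1]$, and $Y$ has a density $q$ with respect to $\nu$ (Lemma A.4). Let $Pg(x)=\mathbb E[g(Y)|X=x]$, and let $\Pi$ average a function over each of $N=d^5$ equal subintervals of $[-1,1]$.

The operator $\Pi P:L^2(q\nu)\to L^2(\nu)$ has rank at most $N$. It preserves constants and maps mean-zero functions to mean-zero functions. It therefore has a singular value decomposition
$$
\Pi Pg=\sum_{j=0}^{N-1}\lambda_j\langle g,\chi_j\rangle_{q\nu}\,\psi_j,\qquad \lambda_0=1,\quad\chi_0=\psi_0=1 .
$$
For $a\in\{0,\dots,N-1\}^d$, let $\lambda_a$, $\chi_a$, and $\psi_a$ be the corresponding products over coordinates. Let $|a|_0$ count the nonzero entries of $a$, and let $Q=q^{\otimes d}$. With $k'=\lceil C_0\ell/b^2\rceil$ for a large absolute constant $C_0$, we replace (3) by
$$
\widehat m(x)=\frac1n\sum_{i=1}^ny_iQ(x_i)\sum_{|a|_0\le k'}\lambda_a\chi_a(x_i)\psi_a(x), \tag{4}
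$$
and again set $\widehat K=\{\widehat m>0\}$. Let $D'$ be the number of terms in the inner sum.

**Theorem 4.** *Let $\mu$ be uniform on $[-1,1]^d$ and let Assumption A hold. If $n\ge e^{\sqrt d}D'/(\delta\varepsilon)^2$, then $\mathbb E[\mu(\widehat K\triangle K)]\le C\varepsilon$. Moreover,*
$$
\log D'\le C\,\frac{\sqrt d}{\varepsilon}\,\log(1/\varepsilon)\log^2d .
$$

The decomposition of $\Pi P$ is one-dimensional and does not depend on the data. Given it, the computation is again polynomial in $n$.

Theorem 4 improves on the exponential bound even at constant accuracy. The closest subexponential result we know concerns the discrete cube $\{-1,0,1\}^d$, where Black, Blais, and Harms (2024) obtain the exponent $d^{3/4}$ up to logarithms. Our proof writes the uniform design, up to a small error, as a mixture of Gaussian designs and applies Theorem 1 within each component.

## 5 Applications

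Let $L=\log(1/\varepsilon)\log d$ for the Gaussian design and $L=\log(1/\varepsilon)\log^2d$ for the uniform design. In this section, $d^{-1/2}\le\varepsilon\le\varepsilon_0$.

### 5.1 Metric entropy and misspecification

The approximations behind Theorems 2 and 4 bound the number of essentially different convex sets. This yields a guarantee that does not require model (1) to hold.

**Corollary 1.** *For either design,*
$$
c\sqrt d/\varepsilon\ \le\ \log\mathcal H(\varepsilon)\ \le\ CL\sqrt d/\varepsilon .
$$
*Suppose that $x_i\sim\mu$ and that the labels $y_i\in\{-1,1\}$ have an arbitrary conditional law. Then $\exp(CL\sqrt d/\varepsilon)$ i.i.d. observations suffice to find, with probability $2/3$, a convex set whose misclassification probability is within $\varepsilon$ of the infimum over convex sets.*

### 5.2 Testing convexity

Chen et al. (2017) give a test under the Gaussian design that uses $d^{O(\sqrt d/\varepsilon^2)}$ observations. They prove a lower bound of $2^{\Omega(\sqrt d)}$ at constant accuracy. The next result determines the dependence on $\varepsilon$.

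**Corollary 2.** *For either design, the smallest sample size of an $\varepsilon$-test of convexity lies between $\exp(c\sqrt d/\varepsilon)$ and $\exp(CL\sqrt d/\varepsilon)$. With the latter sample size, one can also estimate $\inf_{K\text{ convex}}\mu(G\triangle K)$ within $\varepsilon$, with probability $2/3$.*

## 6 Concluding Remarks

A smoothed label can be a poor approximation of the label and still have the right sign. For convex sets, this distinction reduces the exponent of the sample complexity from $\sqrt d/\varepsilon^2$ to $\sqrt d/\varepsilon$, which is optimal up to logarithmic factors.

Three questions are not resolved here. First, the factor $L$ separates our upper and lower exponents. In particular, at constant accuracy under the Gaussian design, the gap between $2^{\Omega(\sqrt d)}$ and $d^{O(\sqrt d)}$ remains. Second, the procedures in Section 5 search over a net, so those results bound sample size and not running time. Third, our argument relies on Gaussian mixtures and does not cover discrete designs.

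## A Appendix

We use four known facts.

**(F1)** Every convex set in $\mathbb R^d$ with nonempty interior has Gaussian surface area at most $4d^{1/4}$ (Ball, 1993). Integrating over the inner and outer parallel sets, which are convex, gives $\gamma\{x:\operatorname{dist}(x,\partial K)\le w\}\le8d^{1/4}w$ for every closed convex $K$.

**(F2)** If $g$ is convex and Lipschitz, then $\mathbb P(g(Z)\le\mathbb E g(Z))\ge1/2$ (Kwapień, 1994).

**(F3)** If $\gamma(B)\ge1/2$, then the points within distance $t$ of $B$ have Gaussian measure at least $\Phi(t)$ (Borell, 1975).

**(F4)** If $g$ is $M$-Lipschitz, then $g(Z)-\mathbb Eg(Z)$ and its negative are each at least $t>0$ with probability at most $e^{-t^2/(2M^2)}$. This is Gaussian concentration.

### A.1 Proof of Theorem 1 (Identification)

For a convex Lipschitz function $g$, define the smoothing bias
$$
B_s(x)=\mathbb E[g(x+sZ)]-g(x)\ge0 .
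$$
If $\|A\|\le s$, then $sZ$ has the law of $AZ$ plus an independent centered vector. Jensen's inequality gives
$$
\mathbb E[g(x+AZ)]\le g(x)+B_s(x). \tag{A.1}
$$
We treat supporting hyperplanes far from the origin and near the origin separately, as Nazarov (2003) does. The first lemma is the second-order bound for the far ones.

**Lemma A.1.** *Let $g\ge0$ be convex, Lipschitz, and positively homogeneous, with $\mathbb Eg(Z)\le2$. Then, for all $s>0$,*
$$
\gamma\{g\le1<g+B_s\}\le11s^2\sqrt d+e^{-0.3d}.
$$

**Proof of Lemma A.1.** The function $s\mapsto B_s(x)$ is convex and vanishes at zero, so $B_s(x)/s$ is nondecreasing. Homogeneity gives $B_s(rx)=rB_{s/r}(x)$. Hence $B_s(rx)$ is nonincreasing in $r>0$.

Write $X\sim\gamma$ as $r\theta$, with independent radius $r$ and direction $\theta$. By Stirling's inequality, the density of $\log r$ is at most
$$
\frac{2(d/2)^{d/2}e^{-d/2}}{\Gamma(d/2)}\le\sqrt d. \tag{A.2}
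$$
The Chernoff bound gives $\mathbb P(r<\sqrt d/2)\le(e^{3/4}/4)^{d/2}\le e^{-0.3d}$.

Put $\beta(\theta)=B_s(\sqrt d\,\theta/2)$. If $r\ge\sqrt d/2$ and $r\theta$ lies in the set of the lemma, then
$$
1-\beta(\theta)<r\,g(\theta)\le1 .
$$
When $\beta(\theta)\le1/2$, this confines $\log r$ to an interval of length at most $2\beta(\theta)$. Its conditional probability given $\theta$ is then at most $2\sqrt d\,\beta(\theta)$. The same bound is trivial when $\beta(\theta)>1/2$.

It remains to bound $\mathbb E\beta(\theta)$. On the event $r\le2\sqrt d$,
$$
\beta(\theta)=\tfrac14B_{4s}(2\sqrt d\,\theta)\le\tfrac14B_{4s}(r\theta).
$$
This event is independent of $\theta$ and has probability at least $3/4$. Since $X+4sZ$ has the law of $\sqrt{1+16s^2}\,Z$,
$$
\mathbb E\beta(\theta)\le\tfrac13\mathbb EB_{4s}(X)=\tfrac13\big(\sqrt{1+16s^2}-1\big)\mathbb Eg(Z)\le\tfrac{16}3s^2 .
$$
Combining the three bounds proves the lemma. ∎

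For the near hyperplanes, a first-order bound suffices. Part (a) below is a version of Nazarov's argument with normal rays.

**Lemma A.2.** *Let $R\ge1$ and $g(x)=\max_{v\in\mathcal V}\{v^\top x-h(v)\}$. Here $\mathcal V$ is a set of unit vectors, $h\le R$ on $\mathcal V$, and the maximum is finite and attained. Suppose $\mathbb Eg(Z)\le R$. Then, for all $s,t>0$,*

*(a) $\gamma\{-t<g\le0\}\le5Rt$;*

*(b) $\int B_s\,d\gamma\le Rs^2$.*

**Proof of Lemma A.2.** Let $S$ consist of the points of $\{-t<g\le0\}$ at which $g$ is differentiable. This omits only a null set. For $x\in S$, the gradient is the maximizing unit vector, so $x^\top\nabla g(x)\le R$.

For $0\le r\le1/R$, put $T_rx=x+r\nabla g(x)$. Using the same maximizer and the Lipschitz property, we get $g(T_rx)=g(x)+r$. Monotonicity of the gradient gives $|T_rx-T_rx'|\ge|x-x'|$, so $T_r$ does not decrease Lebesgue measure. The Gaussian density at $T_rx$ is at least $e^{-rR-r^2/2}\ge e^{-3/2}$ times that at $x$. Thus $\gamma(T_rS)\ge e^{-3/2}\gamma(S)$.

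The sets $T_rS$ for $r\in\{0,t,2t,\dots\}\cap[0,1/R]$ are disjoint, and there are at least $1/(Rt)$ of them. This proves (a).

For (b), let $\alpha=\sqrt{1+s^2}$. Since $h\le R$, we have $g(\alpha x)\le\alpha g(x)+(\alpha-1)R$. Therefore
$$
\int B_s\,d\gamma=\mathbb Eg(\alpha Z)-\mathbb Eg(Z)\le(\alpha-1)\big(\mathbb Eg(Z)+R\big)\le Rs^2. \qquad∎
$$

**Proof of Theorem 1.** The claim is trivial if $K$ is empty. Put $w=2\sigma\sqrt\varepsilon$. By (F1) and (2), the $w$-neighborhood of any convex boundary has measure at most $16\varepsilon$. We also note that $\Phi(\sqrt\varepsilon)\ge1/2+\sqrt\varepsilon/3$ for $\varepsilon\le1/4$.

*Points outside $K$.* Place the $w$-neighborhood of $\partial K$ in $E$. If $x\notin K\cup E$, a separating hyperplane gives
$$
\mathbb P(x+AZ\in K)\le\Phi(-w/\sigma)\le1/2-\sqrt\varepsilon/3 ,
$$
which proves the claim at $x$.

*Splitting $K$.* If $\gamma(K)<\varepsilon$, we add $K$ to $E$ and are done. Otherwise let $R=\sqrt{2\ell}>1$, and let $h$ be the support function of $K$ on the unit sphere. Define
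$$
g_1(x)=\max\Big\{0,\ \sup_{h(v)>R}\frac{v^\top x}{h(v)}\Big\},\qquad g_2(x)=\max_{h(v)\le R}\{v^\top x-h(v)\}.
$$
Then $K=K_1\cap K_2$, where $K_1=\{g_1\le1\}$ and $K_2=\{g_2\le0\}$. The maximum defining $g_2$ is attained because $h$ is lower semicontinuous. If its index set is empty, we take $K_2=\mathbb R^d$ and omit the step for $K_2$.

The function $g_1$ is positively homogeneous and $1/R$-Lipschitz, and $g_2$ is $1$-Lipschitz. Since $\gamma(K)\ge e^{-R^2/2}$, (F4) implies $\mathbb Eg_1(Z)\le2$ and $\mathbb Eg_2(Z)\le R$.

*The set $K_1$.* Add to $E$ the set in Lemma A.1 for $g_1$ and $s=2\sigma$. Its measure is at most $45\varepsilon$, because $\sigma^2\sqrt d\le\varepsilon$ and $e^{-0.3d}\le d^{-1/2}$. Also add the $w$-neighborhood of $\partial K_1$.

For $x\in K\setminus E$, (A.1) gives $\mathbb Eg_1(x+2AZ)\le1$. By (F2), the set $B=\{z:x+2Az\in K_1\}$ has $\gamma(B)\ge1/2$. If $z\in B$ and $|z'|\le\sqrt\varepsilon$, then $|2Az'|\le w$, and convexity gives
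$$
x+A(z+z')=\tfrac12(x+2Az)+\tfrac12(x+2Az')\in K_1 .
$$
By (F3),
$$
\mathbb P(x+AZ\in K_1)\ge\Phi(\sqrt\varepsilon)\ge1/2+\sqrt\varepsilon/3. \tag{A.3}
$$

*The set $K_2$.* Let $B_\sigma$ now be the bias of $g_2$. Add $\{-3\sigma R<g_2\le0\}$ and $\{B_\sigma>\sigma\}$ to $E$. By Lemma A.2 and Markov's inequality, their total measure is at most
$$
15\sigma R^2+\sigma R\le32\sigma\ell\le32\varepsilon .
$$
For $x\in K\setminus E$, (A.1) gives $\mathbb Eg_2(x+AZ)\le-3\sigma R+\sigma\le-2\sigma R$. By (F4),
$$
\mathbb P(x+AZ\notin K_2)\le e^{-2R^2}=\varepsilon^4\le\sqrt\varepsilon/12. \tag{A.4}
$$
Subtracting (A.4) from (A.3) gives $\mathbb P(x+AZ\in K)\ge1/2+\sqrt\varepsilon/4$, as required. The set $E$ does not depend on $A$. ∎

### A.2 Proof of Theorem 2 (Gaussian Upper Bound)

Let $K'=K/\rho$ and $c_a=\int f_KH_a\,d\gamma$. Since $\rho^2+\rho^2\sigma^2=1$, Mehler's formula gives
$$
m(x):=\mathbb E[f_{K'}(x+\sigma Z)]=\mathbb E[f_K(\rho x+\rho\sigma Z)]=\sum_a\rho^{|a|_1}c_aH_a(x).
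$$
Each ray from the origin meets $K$ in an interval. Passing to $K'$ shifts its endpoints by $\log(1/\rho)$ in log-radius. By (A.2),
$$
\gamma(K\triangle K')\le2\sqrt d\,\log(1/\rho)\le\sigma^2\sqrt d\le\varepsilon .
$$
Theorem 1 applied to $K'$ therefore shows that $f_Km\ge\sqrt\varepsilon/2$ outside a set of measure $C\varepsilon$.

The average $n^{-1}\sum_iy_iH_a(x_i)$ has mean $\delta c_a$ and variance at most $1/n$. Also, $\sum_ac_a^2=1$ and $\rho^{2k}\le e^{-k\sigma^2/2}\le\varepsilon^2$. Parseval's identity gives
$$
\mathbb E\int(\widehat m-\delta m)^2d\gamma\le\delta^2\rho^{2k}+D/n\le2\delta^2\varepsilon^2. \tag{A.5}
$$
Outside the exceptional set, misclassification requires $|\widehat m-\delta m|\ge\delta\sqrt\varepsilon/2$. By (A.5) and Markov's inequality, the expected measure of such points is at most $8\varepsilon$. This proves the error bound.

For the size of $D$, we have $\log D\le k\log(d+1)$. Since $\log(1+t)\le\sqrt t$, we also have
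$$
\log D\le d\log(1+k/d)+k\log(1+d/k)\le2\sqrt{dk}.
$$
If $\sigma^2=\varepsilon/\sqrt d$, then $k\le5\ell\sqrt d/\varepsilon$, and the first bound gives the claim. Otherwise $k\le5\ell^3/\varepsilon^2$, and the second bound gives $\log D\le5\ell^{3/2}\sqrt d/\varepsilon$. This suffices because $1\le\ell\le\log d$. ∎

### A.3 Proof of Theorem 3 (Lower Bounds)

For the uniform design, dilate the cube by $\sqrt3$, which does not change the problem. For either design, $X\sim\mu$ then has independent coordinates of unit variance with $\mathbb Ee^{tX_j}\le e^{t^2/2}$. Hence, for unit vectors $\theta$, $\tau>0$, and $0<w\le1$,
$$
\mathbb P(\theta^\top X>\tau)\le e^{-\tau^2/2},\qquad \mathbb P(\sqrt d-w<|X|\le\sqrt d)\ge cw-C/\sqrt d. \tag{A.6}
$$
The second bound is the Berry–Esseen theorem applied to $|X|^2$.

Let $\kappa\ge64$ be a large absolute constant, and suppose $\varepsilon\le1/\kappa$. Put $w=\kappa\varepsilon$ and $\tau^2=\sqrt d/w$. Then $d\ge\kappa^2$ and $\sqrt d\le\tau^2\le d/\kappa$.

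*A random convex set.* Let $\omega$ be the uniform probability measure on the unit sphere, and put $p(r)=\omega\{\theta:r\theta_1>\tau\}$ and $M=1/p(\sqrt d)$. Draw a Poisson process $\Theta$ of intensity $M\omega$, and set
$$
K=\{x:|x|\le\sqrt d,\ \ \theta^\top x\le\tau\text{ for all }\theta\in\Theta\}.
$$
A point $x$ belongs to $K$ with probability $\pi(x)=\mathbf 1[|x|\le\sqrt d]\,e^{-Mp(|x|)}$.

We claim that
$$
\int\min\{\pi,1-\pi\}\,d\mu\ge4\varepsilon. \tag{A.7}
$$
Take $r\in[\sqrt d-w,\sqrt d]$ and $t=\tau/r$. Then $r\ge\sqrt d/2$, $t\le1/4$, and $dt^2\ge1$. The density of $\theta_1$ at $z$ is proportional to $(1-z^2)^{(d-3)/2}$. Its logarithmic derivative is at most $3dt$ in absolute value on $[t,2t]$.

Integrating over $[t,t+1/(dt)]\subset[t,2t]$ shows that the density at $t$ is at most $e^3dt$ times the tail probability. Consequently,
$$
0\le(\log p)'(r)\le e^3dt^2/r\le8e^3/w .
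$$
Thus $c\le Mp(r)\le1$ on this interval, with $c$ independent of $\kappa$. By (A.6), the integral in (A.7) is at least $c\kappa\varepsilon-C\varepsilon$, with constants independent of $\kappa$. Taking $\kappa$ large proves (A.7).

*The labels are nearly independent.* Let $x_1,\dots,x_n$ be i.i.d. from $\mu$. Put $\mathcal C_i=\{\theta:\theta^\top x_i>\tau\}$ if $|x_i|\le\sqrt d$, and let $\mathcal C_i$ be empty otherwise. With $S_\theta=\{x:|x|\le\sqrt d,\ \theta^\top x>\tau\}$, (A.6) gives, for $i\ne j$,
$$
\mathbb E[M\omega(\mathcal C_i\cap\mathcal C_j)]=M\int\mu(S_\theta)^2d\omega\le e^{-\tau^2/2}M\int\mu(S_\theta)\,d\omega\le e^{-\tau^2/2}.
$$
The last step uses $Mp(r)\le1$ for $r\le\sqrt d$.

A point $x_i$ in the ball belongs to $K$ exactly when $\Theta$ misses $\mathcal C_i$. Replace $\mathcal C_i$ by $\mathcal C_i\setminus\bigcup_{j\ne i}\mathcal C_j$. These sets are disjoint, so the modified labels are conditionally independent given the points. The $i$th label changes with probability at most $M\sum_{j\ne i}\omega(\mathcal C_i\cap\mathcal C_j)$, and its mean changes by at most the same amount.

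Let $\mathbb Q$ be the law of the sample when the labels are conditionally independent Bernoulli variables with means $\pi(x_i)$. It follows that the law of the sample labelled by $K$ is within total variation distance $2n^2e^{-\tau^2/2}$ of $\mathbb Q$.

*Part (i).* Partition space into cubes of side $\eta$. Form $G_\eta$ by keeping each cube independently, with probability equal to $\pi$ at its center. As $\eta\to0$, the sample points fall in distinct cubes with probability tending to one. Since $\pi$ is continuous almost everywhere, the law of the sample labelled by $G_\eta$ tends to $\mathbb Q$ in total variation.

For a fixed Borel set $B$, the variance of $\mu(G_\eta\triangle B)$ is at most the largest mass of a cube, which tends to zero. Its mean tends to
$$
\int_{B^c}\pi\,d\mu+\int_B(1-\pi)\,d\mu\ge4\varepsilon .
$$
A finite $\varepsilon$-net exists, by truncation to a large ball and Blaschke's selection theorem. Applying the last display to its members shows that, with probability tending to one, $G_\eta$ is more than $\varepsilon$ from every convex set.

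An $\varepsilon$-test must therefore accept with probability at most $1/3$ under $\mathbb Q$, and at least $2/3$ under the random convex set $K$. Hence $2n^2e^{-\tau^2/2}\ge1/3$. Since $\tau^2=\sqrt d/(\kappa\varepsilon)\ge64$, this proves (i).

*Part (ii).* By Hoeffding's inequality and a union bound, $C(1+\mathcal H(2\varepsilon))/\varepsilon^2$ observations estimate the distances from $G$ to all members of a smallest $2\varepsilon$-net within $\varepsilon$, with probability $2/3$. Accepting when the smallest estimate is at most $4\varepsilon$ gives an $8\varepsilon$-test. After decreasing $c$ and $\varepsilon_0$, part (i) implies
$$
\mathcal H(\varepsilon)\ge\mathcal H(2\varepsilon)\ge\exp(c\sqrt d/\varepsilon). \tag{A.8}
$$

*Part (iii).* Take a maximal family of convex sets with pairwise distances greater than $2\varepsilon$. It is a $2\varepsilon$-net, so it has at least $e^{\mathcal H(2\varepsilon)}$ members. Fix the randomness of an estimator, including any randomly drawn design points. With $n$ binary labels it has at most $2^n$ outputs, and each is within $\varepsilon$ of at most one member. Averaging over the family and the randomness gives $2^n\ge\frac23e^{\mathcal H(2\varepsilon)}$. Now (A.8) proves (iii), after decreasing $c$. ∎

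### A.4 Proof of Theorem 4 (Uniform Upper Bound)

The first lemma writes $\nu$ approximately as a mixture of normal laws.

**Lemma A.3.** *There is a coupling of $X\sim\nu$ with variables $(W,S,\zeta)$, where $S>0$ and $\zeta$ is standard normal and independent of $(W,S)$, such that with probability at least $1-Cd^{-2}$,*
$$
X=W+S\zeta\qquad\text{and}\qquad 1-X^2\le8\Lambda S .
$$

**Proof of Lemma A.3.** Let $\varphi_s$ be the $N(0,s^2)$ density and $J=\lceil2\log_2d\rceil$. For $0\le j\le J$, put
$$
r_j=2^{-j},\qquad s_j=r_j/\Lambda,\qquad I_j=[-1+r_j,1-r_j],\qquad F_j=\mathbf 1_{I_j}*\varphi_{s_j}.
$$
Then $F_0=0$ and $\|F_J-\mathbf 1_{[-1,1]}\|_{L^1(\mathbb R)}\le4d^{-2}$. Since $s_{j-1}=2s_j$,
$$
F_j-F_{j-1}=m_j*\varphi_{s_j},\qquad m_j=\mathbf 1_{I_j}-\mathbf 1_{I_{j-1}}*\varphi_{\sqrt3s_j}.
$$
The function $m_j$ is nonnegative on $U_j=\{t:r_j\le1-|t|\le3r_j\}\subset I_j$. Outside $U_j$, the indicators of $I_j$ and $I_{j-1}$ agree, and the distance to each endpoint of $I_{j-1}$ is at least $r_j$. Hence
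$$
\int_{U_j^c}|m_j|\le4\int_{r_j}^\infty\Phi\Big(-\frac{t}{\sqrt3s_j}\Big)\,\mathrm dt\le Cs_je^{-\Lambda^2/6}=Cs_jd^{-2}.
$$
Summing over $j$, the nonnegative function $\sum_{j=1}^J(m_j\mathbf 1_{U_j})*\varphi_{s_j}$ is within $Cd^{-2}$ of $\mathbf 1_{[-1,1]}$ in $L^1(\mathbb R)$.

Draw $(W,j)$ with density proportional to $m_j\mathbf 1_{U_j}$, and set $S=s_j$. Then $W+S\zeta$ is within $Cd^{-2}$ of $\nu$ in total variation, and we couple it optimally with $X$. The event $|\zeta|>\Lambda$ has probability at most $2d^{-6}$. If it does not occur and the coupling succeeds, then $1-|X|\le4r_j=4\Lambda S$. Finally, $1-X^2\le2(1-|X|)$. ∎

The second lemma gives the properties of the one-dimensional kernel.

**Lemma A.4.** *The variable $Y$ lies in $[-1,1]$, its density satisfies $2/3\le q\le1+10b^2$, and $\lambda_j^2\le1-cb^2$ for $j\ge1$.*

**Proof of Lemma A.4.** Given $V$, the map $x\mapsto x+b(1-x^2)V$ fixes $\pm1$ and has derivative $1-2bVx\in[1/2,3/2]$. It is thus a bijection of $[-1,1]$. Its inverse $x_V$ satisfies $|x_V(y)-y|\le b|V|$.

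With $T=2bVx_V(y)$, we have $q(y)=\mathbb E[(1-T)^{-1}]$ and $|T|\le1/2$, so $q\ge2/3$. Since $\mathbb EV=0$ and $\mathbb EV^2\le1$, we get $\mathbb ET\le2b^2$ and $\mathbb ET^2\le4b^2$. The inequality $(1-T)^{-1}\le1+T+2T^2$ gives the upper bound on $q$.

For the singular values, partition $(-1,1)$ into the intervals
$$
J_i=[\tanh(ib/4),\tanh((i+1)b/4)),\qquad i\in\mathbb Z .
$$
The mass $\nu(J_i)$ is within constant factors of $be^{-|i|b/2}$. Because $\tanh'=1-\tanh^2$ and $|(\log\tanh')'|\le2$, for $x\in J_i$ the length of $J_i\cup J_{i+1}$ is within a factor $e^b\le2$ of $b(1-x^2)/2$. Every point of this union is therefore reached from $x$ with $|V|\le1$. It follows that the law of $Y$ given $X=x$ dominates a constant multiple of the uniform law on $J_i\cup J_{i+1}$.

Let $g\in L^2(q\nu)$ have mean zero. Let $\bar g_i$ and $v_i$ be its mean and variance under the uniform law on $J_i$. Adjacent intervals have comparable lengths, so the domination gives
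$$
\mathcal E:=\mathbb E[\operatorname{Var}(g(Y)|X)]\ge c\sum_i\nu(J_i)\big\{v_i+(\bar g_{i+1}-\bar g_i)^2\big\}. \tag{A.9}
$$
For $i>0$,
$$
e^{-ib/4}|\bar g_i-\bar g_0|\le\sum_{0\le j<i}e^{-(i-j)b/4}\cdot e^{-jb/4}|\bar g_{j+1}-\bar g_j| .
$$
The right side is a convolution with a sequence whose sum is at most $4/b$. Apply Young's inequality, and argue symmetrically for $i<0$, to obtain
$$
\sum_i\nu(J_i)(\bar g_i-\bar g_0)^2\le Cb^{-2}\sum_i\nu(J_i)(\bar g_{i+1}-\bar g_i)^2 .
$$
Together with (A.9) and $q\le2$, this yields
$$
\|g\|_{L^2(q\nu)}^2\le2\int(g-\bar g_0)^2d\nu\le Cb^{-2}\mathcal E .
$$
Hence $\|Pg\|_{L^2(\nu)}^2=\|g\|_{L^2(q\nu)}^2-\mathcal E\le(1-cb^2)\|g\|_{L^2(q\nu)}^2$. Since $\Pi$ is a contraction, the claim follows. ∎

**Proof of Theorem 4.** For the error bound we may assume that $d$ exceeds an absolute constant. Otherwise $C\varepsilon\ge1$ for a suitable $C$. Define
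$$
m_0(x)=\mathbb E\big[f_K\big(x+b\operatorname{diag}(1-x_1^2,\dots,1-x_d^2)Z\big)\big].
$$
Apply Lemma A.3 independently in each coordinate. Its conclusion holds in all coordinates with probability at least $1-C/d$.

Condition on the vectors $W$ and $S$. Apply Theorem 1 to the convex set $\{z:W+\operatorname{diag}(S)z\in K\}$, at the standard Gaussian point $\zeta$. On the event just described, the matrix $A=\operatorname{diag}(b(1-X_j^2)/S_j)$ has norm at most $8\Lambda b=\sigma$. It may depend on $\zeta$ because Theorem 1 holds for all such matrices at once. We conclude that
$$
\mu\{f_Km_0<\sqrt\varepsilon/2\}\le C\varepsilon. \tag{A.10}
$$

Next we compare $m_0$ with $m=(\Pi P)^{\otimes d}f_K$. Conditioning the coordinates of $Z$ on $|Z_j|\le1/(4b)$ changes $m_0$ by at most $4de^{-1/(32b^2)}\le C/d$, and turns it into $P^{\otimes d}f_K$.

Suppose $\min_j(1-|x_j|)\ge d^{-2}$, which fails with probability at most $1/d$. Let $x'$ lie in the same grid cell as $x$. In each coordinate, the normal laws defining $m_0(x)$ and $m_0(x')$ have means and standard deviations that differ by at most $Cd^{-5}$. The standard deviation at $x$ is at least $bd^{-2}$. The two product laws are thus within $Cd^{-2}/b$ in total variation. This is at most $C/d$, since $1/b\le C\sqrt d\log^{3/2}d$.

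Hence $|m(x)-m_0(x)|\le C/d$ at such $x$. Since $\sqrt\varepsilon\ge d^{-1/4}$, (A.10) gives
$$
\mu\{f_Km<\sqrt\varepsilon/4\}\le C\varepsilon. \tag{A.11}
$$

We have $m=\sum_a\lambda_ac_a\psi_a$ with $c_a=\int f_K\chi_aQ\,d\mu$, and $\sum_ac_a^2\le1$ by Bessel's inequality. By Lemma A.4, the terms with $|a|_0>k'$ have total squared norm at most $(1-cb^2)^{k'}\le\varepsilon^2$, provided $C_0$ is large.

The average $n^{-1}\sum_iy_iQ(x_i)\chi_a(x_i)$ has mean $\delta c_a$. Its variance is at most
$$
\frac1n\int Q^2\chi_a^2\,d\mu\le\frac{\sup Q}n\le\frac{e^{10b^2d}}n\le\frac{e^{\sqrt d}}n .
$$
Therefore $\mathbb E\int(\widehat m-\delta m)^2d\mu\le2\delta^2\varepsilon^2$. By (A.11) and Markov's inequality, the expected error is at most $C\varepsilon+32\varepsilon$.

Finally, $D'\le\min\{(dN)^{k'},N^d\}$, so $\log D'\le6\min\{k',d\}\log d$. If $\sigma^2=\varepsilon/\sqrt d$, then $k'\le C(\sqrt d/\varepsilon)\ell\log d$. Otherwise,
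$$
\min\{k',d\}\le\sqrt{k'd}\le C(\sqrt d/\varepsilon)\ell^{3/2}\sqrt{\log d}\le C(\sqrt d/\varepsilon)\ell\log d .
$$
This proves the bound on $D'$. ∎

### A.5 Proof of Corollaries 1 and 2 (Applications)

The lower bounds are contained in Theorem 3. Let $D_*$ be $D$ or $D'$, according to the design. Replace $\widehat m$ by its expectation in the proofs of Theorems 2 and 4. This shows that every convex set is within $C\varepsilon$ of $\{g>0\}$ for some $g$ in a fixed linear space of dimension $D_*$.

These sets form a class of VC dimension at most $D_*$. By Haussler (1995), an $\varepsilon$-separated subfamily of such a class has at most $e(D_*+1)(2e/\varepsilon)^{D_*}$ members, under any probability measure. The same bound therefore holds for a family of convex sets with pairwise distances greater than $(2C+1)\varepsilon$. A maximal such family is a $(2C+1)\varepsilon$-net.

Now divide $\varepsilon$ by a suitable constant. If this violates Assumption A-(iii), first embed the sets as cylinders in a dimension larger by a constant factor, which preserves their pairwise distances. We obtain
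$$
\mathcal H(\varepsilon)\le\mathcal H(\varepsilon/8)\le\exp(CL\sqrt d/\varepsilon).
$$

Take a smallest $(\varepsilon/8)$-net. By Hoeffding's inequality and a union bound, $C(1+\mathcal H(\varepsilon/8))/\varepsilon^2$ observations estimate the misclassification probabilities of all its members within $\varepsilon/8$, with probability $2/3$. On that event, the empirical minimizer is within $3\varepsilon/8$ of the infimum over convex sets. This proves Corollary 1.

When the labels come from a set $G$, the minimum empirical error is within $\varepsilon/4$ of $\inf_K\mu(G\triangle K)$. Accepting when it is at most $\varepsilon/2$ gives an $\varepsilon$-test. This proves Corollary 2. ∎
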